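\documentclass[10pt,reqno]{amsart}
\usepackage{amssymb}
\def\R{{\mathbb R}}\def\C{{\mathbb C}}\def\Z{{\mathbb Z}}
\def\NN{{\mathcal N}^+}\def\FF{{\mathcal F}}\def\GG{{\mathcal G}}
\def\e{\varepsilon}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\capa}{cap}
\DeclareMathOperator{\Res}{Res}
\theoremstyle{plain}
\newtheorem{thm}{Theorem}
\newtheorem{lem}{Lemma}
\newtheorem{cor}{Corollary}
\theoremstyle{definition}
\newtheorem{rem}{Remark}
\newtheorem{example}{Example}
\numberwithin{equation}{section}

\title{Toeplitz Kernels for Arbitrary Symbols}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
For a unimodular function $U$ on the real line, let $c(U)$ be the infimum of those $a$ for which the Toeplitz operator with symbol $e^{-iax}U$ has a non-trivial kernel. The Beurling--Malliavin, gap and type theorems concern this number for special symbols. We find $c(U)$ for every measurable $U$, in terms of local problems on the intervals of a short partition. For continuous symbols the answer is an explicit electrostatic condition.
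\end{abstract}

\maketitle

\section{Introduction}

Let $U$ be a measurable function of modulus one on the real line. The Toeplitz operator with symbol $U$ acts in the Hardy space $H^2$ of the upper half-plane by
$$T_Uf=P_+(Uf),$$
where $P_+$ projects $L^2(\R)$ orthogonally onto $H^2$. Put $S(z)=e^{iz}$. The kernel of $T_{\bar S^aU}$ grows with $a$, so there is a critical exponent
$$c(U)=\inf\{a\in\R\ |\ \ker T_{\bar S^aU}\neq 0\}.$$

Many quantitative forms of the Uncertainty Principle amount to finding this number. Toeplitz operators entered the study of exponential systems in \cite{HNP}. Makarov and Poltoratski \cite{MP1} then reduced a range of completeness and spectral problems to symbols $\bar\Theta J$, where $\Theta$ and $J$ are inner functions.

The known formulas treat symbols $U=e^{i\gamma}$ whose argument is under control in one direction. If $\gamma$ increases, $c(U)$ is given by the Beurling--Malliavin theorem \cite{BM1,BM2}, and it is a density. If $\gamma$ is the argument of $\bar\Theta$, one arrives at the gap and type problems. They were solved by Poltoratski \cite{P1,P2}, after the separated case was settled in \cite{MiP}. Here density is not enough and an energy condition appears. Symbols with $\gamma'\gtrsim-|x|^\kappa$ were studied in \cite{MP2}, up to a factor whose argument grows like $\e|x|^{\kappa+1}$. Sufficient conditions for doubling phases were recently given by Bergman \cite{Be}.

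The problem for two arbitrary meromorphic inner functions was raised in \cite[Section 1.3]{MP2}. In \cite[Section 9]{P3} it is remarked that necessary and sufficient conditions for general inner functions may be out of reach. The recent notes \cite[Lecture 3]{P4} describe most uniqueness problems in general model spaces as unsolved.

The aim of this paper is to find $c(U)$ with no assumptions on $U$. Theorem \ref{main} says that, up to a factor $S^\e$, the existence of a kernel is a local matter. A kernel exists when a Riemann--Hilbert problem on each interval $I_n$ of a short partition has a solution of norm at most $e^{|I_n|}$, and only then. Local principles are familiar in Fredholm theory \cite{Si}. The present one concerns injectivity, and its scale is that of Beurling and Malliavin.

If $U$ is continuous, with arbitrary behavior at infinity, the local problem can be solved explicitly. This covers $\bar\Theta J$ for all meromorphic inner $\Theta$ and $J$. The result, theorem \ref{explicit}, involves a density condition and an energy condition, as in \cite{P1}. It also shows that triviality of the kernel is always detected by a long sequence of intervals. Under a weak lower bound on $\gamma'$ the two conditions merge into one inequality for Green functions, theorem \ref{green}. Finally, theorem \ref{gap} solves the gap problem with an arbitrary meromorphic model space in place of the Paley--Wiener space. As in the classical theory, we do not decide what happens at the critical exponent itself.

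The proofs rest on two lemmas. One cuts an outer function into local pieces, and the other glues local pieces together. We use the Beurling--Malliavin multiplier theorem and Beurling's minimum principle, but not the gap or type theorems. Short partitions, and the correction of a mean value by tent functions, are taken from \cite{MP2,P1}.

\medskip
Here is the plan.
\begin{itemize}
\item Section \ref{kernels} fixes notation and recalls how the classical problems lead to $c(U)$.
\item Section \ref{def} defines the local problem and its explicit form.
\item Section \ref{proof} contains the main theorem and its proof.
\item Section \ref{secgreen} gives the version with Green functions.
\item Section \ref{secgap} treats the gap problem for model spaces.
\item Section \ref{tech} proves the technical lemmas, including those on cutting and gluing.
\end{itemize}

\section{Toeplitz kernels and the critical exponent}\label{kernels}

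We write $\NN$ for the Smirnov class in $\C_+$, $\Pi$ for the measure $dx/(1+x^2)$, and $Pg$ for the Poisson integral of $g\in L^1_\Pi$. The Cauchy integral of a measure or a function is
$$K\mu(z)=\frac1\pi\int\frac{d\mu(t)}{t-z}.$$
Boundary values are always taken from $\C_+$. A function is \emph{symmetric} if $F(\bar z)=\overline{F(z)}$. Standard facts on Hardy spaces and the Hilbert transform can be found in \cite{G}. The letter $C$ denotes positive constants which may change from line to line.

Throughout the paper $1<p\le\infty$. Put
$$N^p[U]=\{f\in H^p\ |\ \overline{Uf}\in H^p\},\qquad c_p(U)=\inf\{a\ |\ N^p[\bar S^aU]\ne0\},$$
with $\inf\emptyset=+\infty$. Thus $c=c_2$. Nothing is lost by taking $|U|=1$. A non-zero bounded symbol with a non-trivial kernel has the form $U\bar O$ with $O$ outer, and its kernel is $N^p[U]$.

Let $K_\Theta=H^2\ominus\Theta H^2$. The following connections are explained in \cite{MP1,P1,P2}.
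\begin{itemize}
\item A Blaschke sequence $\Lambda$ is a uniqueness set for $K_\Theta$ exactly when $N^2[\bar\Theta B_\Lambda]=0$. In particular, the radius of completeness of $\{e^{i\lambda x}\}_{\lambda\in\Lambda}$ is $c(B_\Lambda)/2$.
\item The exponential type of a finite singular measure is $-c(\bar\theta)$, where $\theta$ is the inner function with that Clark measure.
\item The supremum of the spectral gaps of measures on a closed set $X$ is the supremum of $-c(\bar\theta)$ over meromorphic inner $\theta$ whose Clark measure lives on $X$.
\end{itemize}

The next observation is well known; compare \cite{D,HM}.

\begin{lem}\label{sym}
Let $f_0\not\equiv0$ and $\overline{Uf_0}$ belong to $\NN$. Then there is an outer function $f$ such that $Uf=\bar f$ and $|f|\le2|f_0|$ on $\R$.
\end{lem}

\begin{proof}
The two functions have the same outer factor $O$. Hence $UJO=\bar O$, where $J$ is the product of their inner factors. Take $f=(1+J)O$, or $f=iO$ if $J\equiv-1$.
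\end{proof}

\section{The main definition}\label{def}

For a bounded open interval $I=(\alpha,\beta)$ let $x_I$ be its center, $d_I=\dist(0,I)$, and $D_I$ the open disk with diameter $I$. A sequence of disjoint intervals is \emph{short} if
\begin{equation}\label{short}\sum_n\frac{|I_n|^2}{1+d_{I_n}^2}<\infty,\end{equation}
and \emph{long} otherwise. A \emph{short partition} is a short sequence $I_n=(a_n,a_{n+1})$, $n\in\Z$, with $|I_n|\to\infty$ as $n\to\pm\infty$. In a short partition $|I_n|=o(d_{I_n})$.

\medskip\noindent\textbf{The local problem.}
Let $\FF(I,U)$ be the set of functions $F=1+Kg$ such that $g$ is real and vanishes off $I$, $g\in L^q$ for some $1<q<\infty$, and
$$UF=\bar F\quad\text{a.e. on }I.$$
Equivalently, $F-1\in H^q$, $F$ is real off $I$, and $UF=\bar F$ on $I$. Put
$$M_p(I,U)=\inf\{\|F\|_{L^p(I)}\ |\ F\in\FF(I,U)\}.$$
This number depends only on the restriction of $U$ to $I$. Since $g=\Im F$,
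\begin{equation}\label{growth}|F(z)|\le1+\|F\|_{L^1(I)}/\dist(z,I).\end{equation}

Now let $U=e^{i\gamma}$. Whenever we write a symbol in this form, $\gamma$ is a continuous real function. If $p=\infty$ we also assume that $\gamma$ is locally H\"older. Put $\Delta_I\gamma=\gamma(\beta)-\gamma(\alpha)$ and
$$V_\gamma(z)=\frac1{2\pi}\int_I\log\frac{|z-t|}{|I|}\,d\gamma(t).$$
If $\gamma$ has unbounded variation, the integral is defined by integration by parts. Up to a bounded term, $V_\gamma$ is the conjugate function of a continuous function. By Zygmund's theorem, $e^{\pm V_\gamma}$ therefore has bounded $L^q$ norms on horizontal segments near $I$, for all $q<\infty$. In particular $e^{V_\gamma}\in L^p(I)$. Note also that
\begin{equation}\label{shift}0\le V_{\gamma-\e x}-V_\gamma\le\e|I|\quad\text{on }I\qquad(\e>0).\end{equation}

\medskip\noindent\textbf{Main definition.}
Let $A>0$. The interval $I$ is \emph{$A$-screened} for $\gamma$ if there are $k\ge0$ points $x_1,\dots,x_k\in\bar I$, not necessarily distinct, such that
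\begin{equation}\label{density}\Delta_I\gamma+2\pi k\le0\qquad\text{(density condition)}\end{equation}
and
\begin{equation}\label{energy}\Big\|e^{V_\gamma(x)}\prod_{j=1}^k\frac{|x-x_j|}{|I|}\Big\|_{L^p(I)}\le e^{A|I|}\qquad\text{(energy condition).}\end{equation}

We say that a property of intervals \emph{holds generically} in an interval $Q$ if there is a measurable set $E$ with $|E|\le|Q|/10$ such that every interval of length at least $|Q|/4$ with both endpoints in $Q\setminus E$ has the property. We call $Q$ \emph{$A$-obstructed} for $\gamma$ if the property of being $A$-screened does not hold generically in $Q$.

\medskip\noindent\textbf{Physical interpretation.}
Regard $d\gamma/2\pi$ as a signed charge on $I$, interacting by the planar Coulomb law. Concentrated negative charge creates peaks of the potential $V_\gamma$. We may suppress the peaks by adding positive unit charges, provided that the total charge does not become positive. The interval is screened if this brings the potential down to order $|I|$.

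\medskip\noindent\textbf{Key example.}
\emph{If $\gamma'\ge-A$ on $I$, then $V_\gamma\le A|I|$ on $I$. So \eqref{energy} holds with $k=0$ and with $A+1$ in place of $A$. Only the density condition $\Delta_I\gamma\le0$ remains.}

\begin{rem}
It is best to take $k=\lfloor-\Delta_I\gamma/2\pi\rfloor$. For $p=2$ the optimal $x_j$ are the zeros of an orthogonal polynomial. The square of the left side of \eqref{energy} is then $|I|^{-2k}\mathcal D_{k+1}/\mathcal D_k$, where $\mathcal D_k$ is the $k\times k$ Hankel determinant of the moments of $e^{2V_\gamma}dx$ on $I$.
\end{rem}

To compare the two local notions, put $s_\alpha=\gamma(\alpha)/2\pi$ and $s_\beta=\gamma(\beta)/2\pi$. For integers $m_\alpha,m_\beta$ define
$$W(z)=\exp\Big(-\frac12K(\gamma1_I)(z)\Big)\Big(\frac{z-\alpha}{|I|}\Big)^{-m_\alpha}\Big(\frac{z-\beta}{|I|}\Big)^{m_\beta}.$$
This function is symmetric, analytic and zero-free off $\bar I$, and $e^{i\gamma}W=\bar W$ on $I$. At infinity $W\sim(z/|I|)^{m_\beta-m_\alpha}$. Integration by parts gives
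\begin{equation}\label{W}|W(z)|=e^{V_\gamma(z)}\Big(\frac{|z-\alpha|}{|I|}\Big)^{s_\alpha-m_\alpha}\Big(\frac{|z-\beta|}{|I|}\Big)^{m_\beta-s_\beta}.\end{equation}

\begin{lem}\label{compare}
Let $\e|I|\ge8\pi$.

(a) If $I$ is $A$-screened for $\gamma$, then $M_p(I,\bar S^\e e^{i\gamma})\le e^{(A+\e)|I|}$.

(b) If $F\in\FF(I,e^{i\gamma})$ and $\|F\|_{L^p(I)}\le e^{A|I|}$, then $I$ is $(A+\e)$-screened for $\gamma-\e x$.
\end{lem}

\begin{proof}
(a) Form $W$ for $\gamma-\e x$, with $m_\alpha=\lfloor s_\alpha\rfloor$ and $m_\beta=m_\alpha-k$. Since $k\le s_\alpha-s_\beta-4$, both exponents in \eqref{W} are non-negative. Hence $F=W\prod(z-x_j)/|I|$ belongs to $\FF(I,\bar S^\e e^{i\gamma})$, and \eqref{shift} gives the bound.

(b) Form $W$ for $\gamma$, with $m_\alpha=\lceil s_\alpha\rceil$ and $m_\beta=\lfloor s_\beta\rfloor$. Both exponents in \eqref{W} are non-positive. By H\"older's inequality $F/W$ is locally in $H^1$. It is real on $\R$, so it is entire. Its behavior at infinity shows that $F/W=\prod_{j=1}^k(z-\zeta_j)/|I|$ with $k=m_\alpha-m_\beta\le s_\alpha-s_\beta+2$. Let $x_j$ be the point of $\bar I$ nearest to $\zeta_j$. On $I$ we have $|x-x_j|\le|x-\zeta_j|$ and $e^{V_\gamma}\le|W|$. Together with \eqref{shift}, this gives \eqref{density} and \eqref{energy} for $\gamma-\e x$.
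\end{proof}

\section{The main theorem}\label{proof}

\begin{thm}\label{main}
Let $U$ be any measurable unimodular function and let $A>0$. Then $c_p(U)$ is the infimum of those $a$ for which some short partition satisfies
$$M_p(I_n,\bar S^aU)\le e^{A|I_n|}\quad\text{for all }n.$$
\end{thm}

\begin{thm}\label{explicit}
Let $U=e^{i\gamma}$ and let $A>0$. Then
\begin{align*}
c_p(U)&=\inf\{a\ |\ \text{some short partition consists of intervals $A$-screened for }\gamma-ax\}\\
&=\sup\{a\ |\ \text{some long sequence consists of intervals $A$-obstructed for }\gamma-ax\},
\end{align*}
where $\sup\emptyset=-\infty$.
\end{thm}

In particular, the value of $A$ is immaterial. If $\gamma'$ is bounded below, the key example shows that $c_p(U)$ is the infimum of those $a$ for which $\Delta_{I_n}\gamma\le a|I_n|$ on a short partition. This is the Beurling--Malliavin theorem.

We first state the lemmas on which the proofs depend. They are proved in section \ref{tech}. A \emph{gauge} is a function $\rho\in L^1_\Pi$ with Lipschitz constant at most $1/100$ such that $\rho(x)\ge\sqrt{2500+|x|}$. Every gauge is $o(|x|)$. The maximum of two gauges is a gauge, and so is a gauge plus a positive constant. Every non-negative Lipschitz function in $L^1_\Pi$ is at most a constant times a gauge.

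\begin{lem}\label{select}
Let $\rho$ be a gauge.

(a) Any sequence of disjoint intervals $Q$ with $|Q|\le4\max_{\bar Q}\rho$ is short.

(b) Suppose that a property holds generically in every $Q$ with $\rho(x_Q)\le|Q|\le4\rho(x_Q)$. Then there is a short partition whose intervals have the property and satisfy $|I_n|\ge\frac12\sup_{I_n}\rho$. If the hypothesis holds only for $Q$ far enough from the origin, then all but finitely many $I_n$ have the property.
\end{lem}

\begin{lem}[cutting]\label{cut}
Let $f$ be outer in $\C_+$ and let $0<\e<1$. There is a gauge $\rho$ such that the following property of $I$ holds generically in every $Q$ with $|Q|\ge\rho(x_Q)$. There is a symmetric function $F$, analytic in $\hat\C\setminus\bar I$, with $F(\infty)=1$, such that
\begin{enumerate}
\item[(i)] $F=S^{\e/2}Rf$ in $D_I\cap\C_+$, where $R$ is symmetric and analytic in $D_I$;
\item[(ii)] $|F|\le e^{C_0\e|I|}|f|$ in $D_I\cap\C_+$, and $|F|\le e^{C_0\e|I|}$ outside $D_I$.
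\end{enumerate}
Here $C_0$ is an absolute constant.
\end{lem}

By (i), if $Uf=\bar f$, then $\bar S^\e UF=\bar F$ on $I$.

\begin{lem}[gluing]\label{glue}
Let $\{I_n\}$ be a short partition. Let $F_n\in\NN$ extend to symmetric analytic functions in $\hat\C\setminus\bar I_n$, with $F_n(\infty)=1$ and $F_n(z)\ne0$ for $\dist(z,I_n)\ge|I_n|$. Suppose that, with $C$ independent of $n$,
\begin{equation}\label{G}|F_n(z)|\le\frac{e^{C|I_n|}}{\min(1,\dist(z,I_n))^2},\qquad\int_{I_n}\log^+|F_n|\,dx\le C|I_n|^2.\end{equation}
Then for any $\e,B>0$ there is a non-zero $\Phi\in\NN$ such that, a.e.\ on each $I_n$,
$$\Phi=S^\e R_nF_n,\qquad R_n\text{ real},\qquad|R_n(x)|\le\frac{e^{-B|I_n|}}{1+x^2}.$$
\end{lem}

\begin{proof}[Proof of theorem \ref{main}]
Since $U$ can be replaced by $\bar S^aU$, two implications suffice.

\smallskip\noindent
I) \emph{If $c_p(U)<0$, then $M_p(I_n,U)\le e^{A|I_n|}$ on some short partition.}

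Take $\e>0$ so small that $N^p[S^\e U]\ne0$ and $C_0\e\le A$. By lemma \ref{sym} there is an outer $f$ with $S^\e Uf=\bar f$ and $\|f\|_p\le1$. Let $F$ be a function provided by lemma \ref{cut}. By (ii), and since $F-1=O(1/z)$, we have $F-1\in H^q$ with $q=\min(p,2)$. Hence $F\in\FF(I,U)$ and $\|F\|_{L^p(I)}\le e^{C_0\e|I|}$. Lemma \ref{select}(b) gives the partition.

\smallskip\noindent
II) \emph{If $M_p(I_n,U)\le e^{A|I_n|}$ on a short partition, then $c_p(U)\le0$.}

Choose $F_n\in\FF(I_n,U)$ with $\|F_n\|_{L^p(I_n)}\le2e^{A|I_n|}$. The zeros $\zeta$ of $F_n$ with $\dist(\zeta,I_n)\ge|I_n|$ form a finite symmetric set. For each of them multiply $F_n$ by $(z-\zeta')/(z-\zeta)$, where $\zeta'$ is the point of $\bar I_n$ nearest to $\zeta$. The new function is still in $\FF(I_n,U)$, and its modulus on $I_n$ has not increased.

Now \eqref{G} follows from \eqref{growth} and Jensen's inequality. Apply lemma \ref{glue} with $B=A$. We get $\Phi\in\NN$ with $\|\Phi\|_{L^p(I_n)}\le2/(1+d_{I_n}^2)$, so $\Phi\in H^p$. Also $\bar S^{2\e}U\Phi=\bar\Phi$ a.e.\ on $\R$. Thus $c_p(U)\le2\e$ for every $\e>0$.
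\end{proof}

\begin{proof}[Proof of theorem \ref{explicit}]
Again we may take $a=0$.

\smallskip\noindent
1) \emph{If $c_p(U)<0$, there is a gauge $\rho$ such that no $Q$ with $|Q|\ge\rho(x_Q)$ is $A$-obstructed.}

Take $\e$ so small that $c_p(S^\e U)<-\e$ and $(C_0+1)\e\le A$. Apply the argument of part I) to $S^\e U$, with a gauge $\rho\ge32\pi/\e$, and then use lemma \ref{compare}(b). This proves 1). By lemma \ref{select}, it follows that some short partition consists of $A$-screened intervals, and that no long sequence consists of $A$-obstructed ones.

\smallskip\noindent
2) \emph{If all but finitely many intervals of a short partition are $A$-screened, then $c_p(U)\le0$.}

Let $\e>0$. By \eqref{shift} these intervals are $(A+\e)$-screened for $\gamma-\e x$. The increments of $\gamma$ over them are non-positive, so the increment of $\gamma-\e x$ over $(a_{-N},a_N)$ is negative for large $N$. Hence this interval is $A'$-screened for $\gamma-\e x$, with $k=0$ and some $A'$. Use it in place of the $I_n$ that it contains. If $N$ is large, all intervals now satisfy $\e|I|\ge8\pi$. Lemma \ref{compare}(a) and theorem \ref{main} give $c_p(U)\le2\e$.

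\smallskip\noindent
3) \emph{If no long sequence consists of $A$-obstructed intervals, then $c_p(U)\le0$.}

Consider the obstructed $Q$ with $1\le|Q|\le d_Q$, and sort them into classes according to $2^j\le|x_Q|<2^{j+1}$. By Vitali's lemma each class has a disjoint subfamily such that every $Q$ of the class lies in $5Q'$ for a selected $Q'$ with $|Q|\le2|Q'|$. Intervals from different classes with the same $j$ modulo $3$ are disjoint. So the selected intervals form three short sequences.

By lemma \ref{gauge}(a) below there is a gauge with $\rho\ge3|Q'|$ on each $5Q'$. Then $|Q|<\rho(x_Q)$ for all the obstructed $Q$ under consideration. Since $\rho=o(|x|)$, the last part of lemma \ref{select}(b) applies, and we conclude by 2).
\end{proof}

\begin{example}\label{ex}
In general the answer depends on $p$. Let $\gamma$ decrease linearly by $2\pi/3$ on each interval $[n,n+\delta_n]$, where $\delta_n=e^{-n^2}/4$, $n\in\Z$, and be constant between these intervals. We claim that
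$$c_2(e^{i\gamma})=-2\pi/3,\qquad c_4(e^{i\gamma})=4\pi/3.$$
On any $I$ with $|I|\ge1$ we have $e^{V_\gamma(x)}\le e^{C|I|}\dist(x,\Z)^{-1/3}$. So \eqref{energy} holds for $p=2$ with $k=0$, and for $p=4$ with one point placed at each integer. This gives the upper bounds, and \eqref{density} gives the lower bound for $c_2$.

Let $p=4$, let $I$ be an interval of a short partition far from the origin, and let $k\le C|I|$. If $(n-\frac12,n+\frac12)\subset I$ contains no $x_j$, then the left side of \eqref{energy} for $\gamma-ax$ is at least $\delta_n^{-1/12}e^{-C|I|\log|I|}$. This exceeds $e^{A|I|}$. Hence $k\ge|I|-2$, and \eqref{density} forces $a\ge4\pi/3$.
\end{example}

\section{A version with Green functions}\label{secgreen}

Let $E\subset\bar I$ be a compact set of positive capacity, with equilibrium measure $\mu_E$. Its Green function with pole at infinity is
$$g_E(t)=\int\log|t-x|\,d\mu_E(x)-\log\capa E\ \ge0.$$
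For $\gamma\in C^1$ put
$$\GG(I,\gamma)=\sup_E\int_Ig_E\,d\gamma.$$
This is essentially the functional of Mhaskar and Saff, see \cite[Chapter IV]{ST}. Global dual criteria with Green functions and Jensen measures, for subharmonic minorants and zero sets, appear in the work of Koosis \cite{K} and Khabibullin \cite{Kh}.

\begin{thm}\label{green}
Let $\gamma\in C^1(\R)$ satisfy $\gamma'\ge-e^{\omega}$, where $\omega\ge0$ is Lipschitz and belongs to $L^1_\Pi$. Then for every $1<p\le\infty$
$$c_p(e^{i\gamma})=\inf\Big\{a\ \Big|\ \sup_n\frac{\GG(I_n,\gamma-ax)}{|I_n|}<\infty\ \text{ for some short partition}\Big\}.$$
In particular, $c_p(e^{i\gamma})$ does not depend on $p$, and $c_p(e^{it\gamma})=t\,c_p(e^{i\gamma})$ for $t>0$.
\end{thm}

The hypothesis holds for $\bar\Theta J$ if $J$ is any meromorphic inner function and, say, $|\Theta'|\le C\exp(|x|^\kappa)$ with $\kappa<1$. Example \ref{ex} shows that some such hypothesis is needed.

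\begin{proof}
The hypothesis is preserved by adding a linear function to $\gamma$, so we take $a=0$. Fix a gauge with $\omega\le C\rho$. For an interval $I$ put $y=\exp(-\sup_I\omega)$. Since $\int_\R\frac12\log(1+y^2/s^2)\,ds=\pi y$, the lower bound on $\gamma'$ gives
\begin{equation}\label{lift}V_\gamma(x)\le V_\gamma(x+iy)+1,\qquad x\in\bar I.\end{equation}
For a signed measure $\nu$ on $\bar I$ write $V^\nu(z)=\int\log(|z-t|/|I|)\,d\nu(t)$. Then
\begin{equation}\label{recip}\int V^\nu d\mu_E=\int g_E\,d\nu+\nu(\bar I)\log\frac{\capa E}{|I|}.\end{equation}

\smallskip\noindent
I) Let $c_p(e^{i\gamma})<0$. By step 1) in the proof of theorem \ref{explicit} and lemma \ref{select}(b), there is a short partition into $1$-screened intervals with $\sup_{I_n}\omega\le C|I_n|$. Let $I$ be one of them, and put $\nu=\frac1{2\pi}d\gamma|_I+\sum\delta_{x_j}$.

Let $V^\nu$ attain its maximum over $\bar I$ at $x_0$. Since $\nu(\bar I)\le0$, the maximum principle shows that $u=V^\nu(x_0)-V^\nu$ is non-negative in $\C$. It is harmonic in $\C_+$, and $u(x_0+iy)\le1$ by \eqref{lift}. So the integral of $u$ over $(x_0-y,x_0+y)$ is at most $2\pi y$. One half of this interval lies in $I$, and Jensen's inequality gives
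$$y^{1/p}e^{V^\nu(x_0)-2\pi}\le\|e^{V^\nu}\|_{L^p(I)}\le e^{|I|}.$$
Thus $V^\nu\le C|I|$ on $\bar I$. The last term of \eqref{recip} is non-negative, and $g_E(x_j)\ge0$. Hence $\GG(I,\gamma)\le2\pi C|I|$.

\smallskip\noindent
II) Let $\GG(I_n,\gamma)\le C|I_n|$ on a short partition. Shrinking $E$ to a point in \eqref{recip} shows that $\Delta_{I_n}\gamma\le0$. Replacing $\gamma$ by $\gamma-\e x$ does not increase $\GG$, so we may assume that $\Delta_{I_n}\gamma<0$.

Fix $I=I_n$. We use the equilibrium problem with a continuous external field \cite[Theorem I.1.3]{ST}. It provides a positive measure $\sigma_n$ on $\bar I$, of finite energy and of mass $-\Delta_I\gamma/2\pi$, and a constant $\lambda$ with the following properties. For $\nu_n=\frac1{2\pi}d\gamma|_I+\sigma_n$ we have $V^{\nu_n}\le\lambda$ quasi-everywhere on $\bar I$, with equality quasi-everywhere on the support $E$ of $\sigma_n$. Since $\nu_n(\bar I)=0$ and $g_E=0$ $\sigma_n$-a.e., \eqref{recip} gives
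$$\lambda=\frac1{2\pi}\int_Ig_E\,d\gamma\le C|I|.$$
By the domination principle \cite[Theorem II.3.2]{ST}, $\int\log|z-t|\,d\nu_n(t)\le C|I_n|$ for all $z\in\C$.

Starting from $a_0$, group consecutive intervals into blocks $J$. Each block is the shortest one whose length is at least the value of $\rho$ at its starting point. Either $|J|$ is at most twice that value, or it is at most twice the length of the last interval in $J$. So the blocks form a short partition, and $\sup_J\omega\le C|J|$.

Fix a block $J$, and take $V_\gamma$, $V^\sigma$ and $y$ relative to $J$. Let $\sigma$ be the sum of the $\sigma_n$ with $I_n\subset J$. Adding the bounds above, we get $V_\gamma+V^\sigma\le C|J|$ in $\C$. The distribution function $\phi$ of $\sigma$ is continuous. Let $k$ be the integer part of the mass of $\sigma$, and choose $x_j$ with $\phi(x_j)=j$ for $1\le j\le k$. Then \eqref{density} holds. The counting function of the $x_j$ differs from $\phi$ by at most $1$. Integrating by parts, we obtain for $x\in J$
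$$\sum_j\log\frac{|x-x_j|}{|J|}\le\sum_j\log\frac{|x+iy-x_j|}{|J|}\le V^\sigma(x+iy)+C\log\frac{2|J|}y.$$
Adding \eqref{lift}, we see that \eqref{energy} holds on every block, with $A$ independent of the block. Theorem \ref{explicit} gives $c_p(e^{i\gamma})\le0$.
\end{proof}

We can now replace $S$ by a more general function, as asked in \cite{MP2}. There $\sigma'\asymp|x|^\kappa$ and the argument of $U$ obeys a one-sided bound. Here $U$ is arbitrary.

\begin{cor}
Let $U$ be measurable and unimodular. Let $\sigma\in C^1(\R)$ satisfy $c_0\le\sigma'\le e^\omega$, with $c_0>0$ and $\omega$ as in theorem \ref{green}. Then $\inf\{a\ |\ N^p[e^{-ia\sigma}U]\ne0\}$ equals the infimum of those $a$ for which $M_p(I_n,e^{-ia\sigma}U)\le e^{|I_n|}$ on some short partition.
\end{cor}

\begin{proof}
Theorem \ref{green} gives $c_\infty(e^{-i\delta\sigma})\le-\delta c_0$ for $\delta>0$. Multiplying elements of kernels, we see that $c_p(e^{-ia\sigma}U)\le0$ implies $c_p(e^{-i(a+\delta)\sigma}U)<0$. Each of the two conditions at $a$ implies the first inequality, and the second inequality implies both conditions at $a+\delta$. This follows from the definition of $c_p$ and theorem \ref{main}.
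\end{proof}

\section{The gap problem for model spaces}\label{secgap}

Let $\Theta=e^{i\varphi}$ be a meromorphic inner function. For a finite measure $\mu$, we say that $K\mu$ is \emph{divisible} by $\Theta$ if $K\mu=\Theta K(\bar\Theta\mu)$ in $\C_+$. This means that $\bar\mu$ annihilates the reproducing kernels of $K_\Theta$.

For a closed set $X\subset\R$, let $G_X(\Theta)$ be the supremum of those $a>0$ for which $X$ carries a finite measure $\mu\ne0$ with $K\mu$ divisible by $\Theta S^a$. In this section the supremum of the empty set is $0$. The number $G_X(1)$ is the gap characteristic of \cite{P1}.

\begin{thm}\label{gap}
$G_X(\Theta)$ is the supremum of those $a>0$ for which there are a short partition and a constant $A$ such that each $I=I_n$ contains distinct points $x_1,\dots,x_N\in X$ with
\begin{equation}\label{gapcond}2\pi N\ge\Delta_I\varphi+a|I|,\qquad\sum_{j=1}^Ne^{V_\varphi(x_j)}\prod_{k\ne j}\frac{|I|}{|x_j-x_k|}\le e^{A|I|}.\end{equation}
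\end{thm}

For $\Theta=1$, the logarithms of the $N$ terms in \eqref{gapcond} add up, within $N\log|I|$, to the numerator in the energy condition of \cite{P1}.

\begin{proof}
I) Let $X$ carry a non-zero measure whose Cauchy integral is divisible by $\Theta S^a$. By de Branges' extreme point lemma \cite[Theorem 66]{dB}, in the form given in the last section of \cite{P1}, there is such a measure $\mu$ on a discrete set $\Gamma\subset X$.

Put $f_0=K\mu/(\Theta S^a)\in\NN$. On $\R$ we have $\overline{\Theta S^af_0}=K\bar\mu\in\NN$. Lemma \ref{sym} gives an outer $f$ with $\Theta S^af=\bar f$ and $|f|\le2|K\mu|$ on $\R$. By reflection, $f$ continues meromorphically across $\R$. Its real poles are simple and lie in $\Gamma$, and their residues are summable.

Apply lemmas \ref{cut} and \ref{select}(b) with a small $\e$ and a large gauge, adding $\Gamma$ to the exceptional sets. On each interval $I$ of the resulting partition we get $F$ with $e^{i\gamma}F=\bar F$, where $\gamma=\varphi+(a-\e)x$. Form $W$ for $\gamma$, with $m_\alpha=\lceil s_\alpha\rceil$ and $m_\beta=\lfloor s_\beta\rfloor$. Then $F/W$ is real on $\R$ and bounded near $\alpha$ and $\beta$. So it is a rational function with simple poles $x_j\in\Gamma\cap I$. At infinity it behaves like $(z/|I|)^{-N}$, where $N=m_\beta-m_\alpha$ and $2\pi N\ge\Delta_I\varphi+(a-2\e)|I|$. Thus $F/W=\sum r_j/(z-x_j)$ with real $r_j$, and
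$$\sum r_jx_j^l=0\quad(0\le l<N-1),\qquad\sum r_jx_j^{N-1}=|I|^N.$$
By \eqref{W} and lemma \ref{cut}(ii), $\sum|r_j|e^{V_\gamma(x_j)}\le e^{C|I|}$.

Minimize the last sum subject to these $N$ linear constraints. The minimum is attained at a vector with at most $N$ non-zero coordinates. By Vandermonde's formula there are exactly $N$ of them, and they equal $|I|^N/\prod_{k\ne j}(x_j-x_k)$, the product being over the retained points. Since $V_\gamma=V_\varphi+O(|I|)$ on $I$, we get \eqref{gapcond} with $a-2\e$.

\smallskip\noindent
II) Let \eqref{gapcond} hold. Take $0<\e<a/5$ and put $\gamma=\varphi+(a-\e)x$, $\Theta_1=e^{i\gamma}$. After merging finitely many intervals and increasing $A$, we may assume that $\e|I_n|\ge6\pi$ for all $n$.

Fix $I=I_n$ and let $r(z)=\dist(z,\{\alpha,\beta\})$. Form $W$ for $\gamma$, with $m_\alpha=\lfloor s_\alpha\rfloor-1$ and $m_\beta=m_\alpha+N$. Both exponents in \eqref{W} are at least $1$. Put
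$$F=F_n=W\prod_j\frac{|I|}{z-x_j}.$$
Then $F(\infty)=1$, $F$ has no zeros off $\bar I$, $\Theta_1F=\bar F$ on $I$, and
\begin{equation}\label{res}\sum_j\frac{|I|}{r(x_j)}\,|\Res_{x_j}F|\le e^{C|I|}.\end{equation}

We check \eqref{G}. Let $b=\arg(1+\Theta_1)\in[-\frac\pi2,\frac\pi2]$ and $Y=\exp K(b1_I)$. Put $z_0=x_I+i|I|$. The function $\log(1+\Theta_1)$ is recovered from its imaginary part $b$, so for $x\in I$
$$\frac{Y(x)}{Y(z_0)}=\frac{1+\Theta_1(x)}{1+\Theta_1(z_0)}\exp\Big(-\frac1\pi\int_{\R\setminus I}\Big[\frac1{t-x}-\frac1{t-z_0}\Big]b(t)\,dt\Big).$$
Since $|Y(z_0)|\le C$ and $|\Theta_1(z_0)|\le1/2$, this gives $|Y(x)|\le C(|I|/r(x))^{1/2}$. Also $b\equiv\gamma/2$ modulo $\pi$, so $FY$ is real on $\R$. It is therefore a rational function with at most simple poles at the $x_j$, and it equals $1$ at infinity. By \eqref{res} the moduli of its residues add up to at most $e^{C|I|}$. Finally,
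$$\big|\log|Y(z)|\big|\le\frac12\int_I\frac{dt}{|t-z|}\le\log\Big(1+\frac{|I|}{\dist(z,I)}\Big)+C.$$
These facts give the first bound in \eqref{G}. The second follows from the weak type estimate for $FY$ and the $L^2$ estimate for $\log|Y|$.

Apply lemma \ref{glue} with a large $B$. Put $\Phi_1=S^\e\Phi$ and $\Theta_2=\Theta S^{a-5\e}$, so that $\Theta_2\Phi_1=\bar\Phi_1$ on $\R$. Let $H=\Theta_2\Phi_1$ in $\C_+$ and $H(z)=\overline{\Phi_1(\bar z)}$ in $\C_-$. Away from the chosen points of $X$, the boundary values of $\Phi_1$ are locally bounded. So $H$ is meromorphic in $\C$, with at most simple poles at these points. Its residues are summable by \eqref{res}.

Let $\mu$ be the finite measure on $X$ such that $H-K\mu$ is entire. This difference is in the Smirnov class in both half-planes, so it has zero exponential type by Krein's theorem. It tends to $0$ along the imaginary axis, because of the factor $S^\e$. Hence $H=K\mu$, and $\mu\ne0$. The same argument gives $H/\Theta_2=K(\bar\Theta_2\mu)$. Thus $G_X(\Theta)\ge a-5\e$.
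\end{proof}

\section{Technical lemmas}\label{tech}

We use three classical results.

\begin{itemize}
\item \emph{Beurling's minimum principle} \cite{B}. Let $z_n\to\infty$ be a hyperbolically separated sequence in $\C_+$ with $\sum(\Im z_n/|z_n|)^2=\infty$. If a positive harmonic function satisfies $u(z_n)\ge\Im z_n$ for all $n$, then $u(z)\ge\Im z$ in $\C_+$.
\item \emph{The multiplier theorem} \cite{BM1}, see also \cite{K}. If $\rho\ge0$ is Lipschitz and belongs to $L^1_\Pi$, there are non-zero entire functions $m$ of arbitrarily small exponential type with $|m|\le e^{-\rho}$ on $\R$.
\item \emph{A consequence of Ingham's inequality} \cite{I}. If $a_{n+1}-a_n\to\infty$ as $n\to\pm\infty$, there are non-zero entire functions of arbitrarily small exponential type, bounded on $\R$, that vanish at all $a_n$.
\end{itemize}

In the last two statements the functions can be taken real on $\R$.

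\begin{lem}\label{gauge}
(a) Let a family of intervals $Q$, not necessarily disjoint, satisfy \eqref{short}, and let $A>0$. Then there is a gauge with $\rho\ge A|Q|$ on each $5Q$.

(b) If $0\le g\in L^1_\Pi$, there is a gauge such that $Pg(x+iy)\le y$ whenever $y\ge\rho(x)$.
\end{lem}

\begin{proof}
(a) Put $t_Q(x)=((A+1)|Q|-|x-x_Q|/100)_+$. For all but finitely many $Q$, the support of $t_Q$ lies within distance $(1+d_Q)/4$ of $x_Q$, and then $\int t_Q\,d\Pi\le C|Q|^2/(1+d_Q^2)$. Take for $\rho$ the supremum of all $t_Q$ and $\sqrt{2500+|x|}$.

(b) Suppose that $y\ge1$ and $Pg(x+iy)>y$. Take a dyadic interval $Q\ni x$ with $|Q|\le y<2|Q|$. By Harnack's inequality $Pg(x_Q+i|Q|)\ge c|Q|$, with an absolute $c>0$. The points $x_Q+i|Q|$ are hyperbolically separated, and $Pg(iy)=o(y)$. By Beurling's principle the intervals $Q$ that arise in this way satisfy \eqref{short}. Apply (a) with $A=2$.
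\end{proof}

\begin{proof}[Proof of lemma \ref{select}]
(a) By the Lipschitz condition, $\rho\ge|Q|/5$ and $1+|x|\le C(1+d_Q)$ on $Q$. Hence $|Q|^2/(1+d_Q^2)\le C\int_Q\rho\,d\Pi$.

(b) Put $b_0=0$, $b_{j+1}=b_j+\rho(b_j)$ for $j\ge0$, and $b_{j-1}=b_j-\rho(b_j)$ for $j\le0$. Let $J_j=(b_j,b_{j+1})$ and $Q_n=(b_{2n},b_{2n+3})$. On $\bar Q_n$ the gauge stays within $2\%$ of $\rho(x_{Q_n})$, and so do the lengths of the three intervals $J_j\subset Q_n$. Thus the hypothesis applies to $Q_n$. Let $E_n$ be its exceptional set.

The interval $J_{2n}$ lies in $Q_{n-1}\cap Q_n$, and each of $E_{n-1}$, $E_n$ has measure less than $|J_{2n}|/3$. Choose $a_n\in J_{2n}\setminus(E_{n-1}\cup E_n)$. Then $J_{2n+1}\subset I_n\subset Q_n$. So $|I_n|\ge|Q_n|/4$ and $I_n$ has the property. The partition is short by (a). In the second case take $E_n=\emptyset$ for the finitely many $Q_n$ near the origin.
\end{proof}

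\begin{proof}[Proof of lemma \ref{cut}]
Let $h=\log|f|\in L^1_\Pi$. Let $\delta$ be a small absolute multiple of $\e$, to be fixed below. In this proof the constants $C$ are absolute. By lemma \ref{gauge}(b) there is a gauge $\rho\ge\delta^{-2}$ such that $P|h|(x+iy)\le\delta^2y$ for $y\ge\rho(x)$.

\smallskip\noindent\emph{Step 1: the exceptional set.}
Let $l=|Q|\ge\rho(x_Q)$. Then
$$\int\frac{|h(t)|\,dt}{l^2+(t-x_Q)^2}\le\pi\delta^2.$$
Let $h_1$ be the restriction of $h$ to $\{|t-x_Q|<3l\}$, so that $\|h_1\|_1\le C\delta^2l^2$. Write $L=\log f=L_1+L_2$ with $L_1=-iKh_1$. The function $L_2$ extends analytically to the disk $|z-x_Q|<3l$, and it is imaginary on the real diameter. For $|z-x_Q|\le2l$,
$$|L_2'(z)|\le\frac1\pi\int_{|t-x_Q|\ge3l}\frac{|h(t)|\,dt}{|t-z|^2}\le C\delta^2.$$
Choose the branch of $L$ with $|L_2(x_Q)|\le\pi$. Then $|L_2|\le C\delta^2l$ for $|z-x_Q|\le2l$.

Let $E$ be the set where the non-tangential maximal function of $L_1$, taken over cones of a large fixed aperture, exceeds $\delta l$. By the weak type inequality, $|E|\le C\|h_1\|_1/(\delta l)\le C\delta l\le l/10$.

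\smallskip\noindent\emph{Step 2: separating the singularities.}
Let $I=(\alpha,\beta)$ with $\alpha,\beta\in Q\setminus E$ and $|I|\ge l/4$. Put
$$r(z)=\dist(z,\{\alpha,\beta\}),\qquad\ell(z)=\log\big(2+|I|/r(z)\big).$$
Consider the two circular arcs in $\C_+$ that join $\alpha$ to $\beta$ and make angles $\pi/4$ and $3\pi/4$ with $I$. The closed crescent between them lies in the disk $|z-x_Q|\le2l$, and in the union of the cones at $\alpha$ and $\beta$. So $|L|\le C\delta|I|$ there.

Extend $L$ to $\C_-$ by symmetry. The arcs and their reflections form an inner contour $\Gamma_1$ and an outer contour $\Gamma_2$. Put
$$\Psi_j(z)=\frac1{2\pi i}\oint_{\Gamma_j}\frac{L(\zeta)\,d\zeta}{\zeta-z}.$$
These functions are symmetric. Between the contours $\Psi_2-\Psi_1=L$, by Cauchy's formula in the crescents. Hence the formulas
$$\Lambda=L-\Psi_2\ \text{ inside }\Gamma_2,\qquad\Lambda=-\Psi_1\ \text{ outside }\Gamma_1$$
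define a symmetric analytic function in $\hat\C\setminus\bar I$ with $\Lambda(\infty)=0$.

The circle $\partial D_I$ runs between the contours and meets each of them at the angle $\pi/4$. So $r(z)\le C\dist(z,\Gamma_2)$ in $D_I$, and $r(z)\le C\dist(z,\Gamma_1)$ outside $D_I$. Therefore
\begin{equation}\label{Lam}|\Lambda-L|\le C_1\delta|I|\,\ell\ \text{ in }D_I\setminus I,\qquad|\Lambda|\le C_1\delta|I|\,\ell\ \text{ outside }D_I,\end{equation}
with an absolute $C_1$.

\smallskip\noindent\emph{Step 3: the endpoints.}
By \eqref{Lam}, $e^\Lambda$ may grow near $\alpha$ and $\beta$ like a power of order $C_1\delta|I|$. We cancel this growth at the price of the factor $S^{\e/2}$. Let $x_0$ be a point of $(2\pi/\e)\Z$ nearest to $x_I$. Then $|x_0-x_I|\le\pi/\e\le|I|/4$. Put
$$\chi(z)=\exp\Big(\frac\e{2\pi}\int_I\frac{t-x_0}{t-z}\,dt\Big).$$
This function is symmetric, and $\chi(\infty)=1$. In $D_I\cap\C_+$ it equals $e^{i\e(z-x_0)/2}=\pm S^{\e/2}$ times a symmetric function analytic in $D_I$. Integration by parts gives
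$$\frac{2\pi}\e\log|\chi(z)|=(\beta-x_0)\log\frac{|z-\beta|}{|I|}+(x_0-\alpha)\log\frac{|z-\alpha|}{|I|}-\int_I\log\frac{|z-t|}{|I|}\,dt.$$
Both coefficients are at least $|I|/4$. We use this formula for $|z-x_I|\le2|I|$ and the definition of $\chi$ elsewhere. The result is
$$\log|\chi|\le\e|I|\Big(C_0-\frac\ell{8\pi}\Big).$$
Fix $\delta$ so that $C_1\delta\le\e/8\pi$. Then $F=e^\Lambda\chi$ satisfies (i) and (ii).
\end{proof}

\begin{proof}[Proof of lemma \ref{glue}]
Put $\e_1=\e/6$. For $|z-x_{I_n}|>\frac32|I_n|$ the function $F_n$ has no zeros, and $\log|F_n|\le C|I_n|$. Since $F_n(\infty)=1$, the Borel--Carath\'eodory inequality gives
\begin{equation}\label{far}|\log F_n(z)|\le\frac{C|I_n|^2}{|z-x_{I_n}|}\qquad\text{for }|z-x_{I_n}|\ge2|I_n|.\end{equation}
This decay is too slow for us to multiply the $F_n$ directly. We improve it on larger blocks.

\smallskip\noindent\emph{Step 1: blocks.}
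Let $\eta>0$ be small. Starting from $a_0$ in both directions, group consecutive intervals into blocks $J$. Each block is the shortest one in which all the intervals satisfy $|I_n|\le\eta|J|$. Such blocks exist because $|I_n|=o(d_{I_n})$. By minimality, $|J|\le(1+1/\eta)\max_{I_n\subset J}|I_n|$. So the blocks form a short partition. Call a block \emph{central} if $|x_J|<6|J|$. There are only finitely many central blocks.

Let $J$ be non-central. Since $\sum_{I_n\subset J}|I_n|^2\le\eta|J|^2$, \eqref{far} gives
$$\Big|\sum_{I_n\subset J}\log F_n(z)\Big|\le\frac{C\eta|J|^2}{|z-x_J|}\qquad\text{for }|z-x_J|\ge3|J|.$$
The derivative of this sum at $0$ is real. By Cauchy's estimate its modulus is at most $C\eta|J|^2/x_J^2$.

Let $T_J(t)=\dist(t,\R\setminus J)$. Then $|KT_J|\le C|J|$ everywhere, and $(KT_J)'(0)\ge c|J|^2/x_J^2$. Hence there are a real $\tau_J$ with $|\tau_J|\le C\eta$ and a positive $\varkappa_J$ with $|\log\varkappa_J|\le C|J|$ such that
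$$\Phi_J=\varkappa_J\,e^{\tau_JKT_J}\prod_{I_n\subset J}F_n\qquad\text{satisfies}\qquad\Phi_J(0)=1,\quad\Phi_J'(0)=0.$$
The constants so far do not depend on $\eta$. Fix $\eta$ so that all $|\tau_J|\le\e_1$. For central blocks define $\Phi_J$ with $\tau_J=0$ and $\varkappa_J=1$.

For non-central $J$, the function $z^{-2}(z-x_J)^2\log\Phi_J(z)$ is analytic for $|z-x_J|\ge3|J|$, including the points $0$ and $\infty$. On the boundary circle it is bounded by $C|J|^3/x_J^2$. By the maximum principle,
\begin{equation}\label{atom}|\log\Phi_J(z)|\le C\frac{|z|^2}{x_J^2}\,\frac{|J|^3}{|z-x_J|^2}\qquad\text{for }|z-x_J|\ge3|J|.\end{equation}

\smallskip\noindent\emph{Step 2: the product.}
By \eqref{atom} the product $\Phi_0=\prod_J\Phi_J$ converges locally uniformly, and it is not identically zero. Its tails are analytic across any given bounded interval. Summing over non-central blocks, put
$$\Omega=\sum_Jk_J,\qquad k_J(x)=\frac{x^2}{x_J^2}\,\frac{|J|^3}{|J|^2+(x-x_J)^2}.$$
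The function $\Omega$ is locally bounded. It belongs to $L^1_\Pi$, because $\int k_J\,x^{-2}dx=\pi|J|^2/x_J^2$. Note that $k_J(x)\ge|J|/40$ for $|x-x_J|\le3|J|$.

Use \eqref{atom} for $|x-x_J|\ge3|J|$ and \eqref{G} for the remaining $x$. This shows that $w=\sum_J\log^+|\Phi_J|$ belongs to $L^1_\Pi$. Each factor is in $\NN$, so $\log|\Phi_0|\le Pw$ in $\C_+$. Thus $\Phi_0\in\NN$.

Put $v=\sum\tau_JT_J$, so that $|v'|\le\e_1$. All $F_m$ with $m\ne n$ are real on $I_n$. Hence the same estimates give, a.e.\ on $I_n$,
\begin{equation}\label{prod}\Phi_0=e^{iv}R_n^0F_n,\qquad R_n^0\text{ real},\qquad|R_n^0(x)|\le\frac{Ce^{C\Omega(x)}}{\min(1,\dist(x,\{a_m\}))^4}.\end{equation}
Also $|I_n|\le C(1+\Omega)$ on $I_n$.

\smallskip\noindent\emph{Step 3: a Lipschitz majorant.}
Let $\rho$ be the gauge given by lemma \ref{gauge}(b) for $g=\Omega$. We claim that $\Omega\le C\rho$. It is enough to consider large $|x|$, for which $y=\rho(x)\le|x|/2$.

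The blocks with $|J|+|x-x_J|\le y$ are disjoint and lie in $(x-y,x+y)$. For them $k_J(x)\le4|J|$, so they contribute at most $8y$ to $\Omega(x)$. For every other block, $k_J(x)\le Ck_J(t)$ whenever $|t-x|\le y$. So the other blocks contribute at most
$$\frac Cy\int_{x-y}^{x+y}\Omega\,dt\le C\,P\Omega(x+iy)\le Cy.$$

\smallskip\noindent\emph{Step 4: removing $v$.}
We use a standard device, compare \cite{HM}. The function $\phi=\e_1x-v$ is non-decreasing and Lipschitz. Put $b=\phi-\pi\lfloor\phi/\pi\rfloor$ and
$$Z(z)=\exp\Big(\frac1\pi\int\Big[\frac1{t-z}-\frac t{1+t^2}\Big]b(t)\,dt\Big).$$
Then $Z$ is outer, and $e^{-i\phi}Z$ is real on $\R$. For $s>0$ we have $b(x+s)-b(x-s)\le\phi(x+s)-\phi(x-s)\le4\e_1s$. So the points $t$ with $|t-x|<1$ contribute at most a constant to $\log|Z(x)|$. The other points contribute $O(\log(2+|x|))$, because $b$ is bounded. Hence $\log|Z|\le C\rho$ on $\R$.

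\smallskip\noindent\emph{Step 5: multipliers.}
Choose non-zero entire functions $\psi$ and $m$, real on $\R$ and of exponential type at most $\e_1$, as follows. The function $\psi$ is bounded on $\R$ and vanishes at all $a_n$. By Bernstein's inequality, $|\psi(x)|\le C\min(1,\dist(x,\{a_n\}))$. The function $m$ satisfies $|m|\le e^{-B'\rho}$ on $\R$, where $B'$ is large.

Then $S^{5\e_1}\psi^4m\in H^\infty$, so
$$\Phi=\Phi_0\,Z\,S^{5\e_1}\psi^4m$$
is a non-zero element of $\NN$. By \eqref{prod}, on $I_n$ we have $\Phi=S^\e R_nF_n$ with $R_n$ real and $|R_n|\le e^{(C-B')\rho}$, where $C$ does not depend on $B'$. On $I_n$ both $|I_n|$ and $\log(1+x^2)$ are at most $C\rho$. So a large enough $B'$ gives the required bound.
\end{proof}

\end{document}
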